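\documentclass[10pt]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\bh}{\mathbf h}
\newcommand{\bn}{\mathbf n}
\newcommand{\bs}{\mathbf s}
\newcommand{\sT}{\mathsf T}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
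\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\sgn}{sgn}

\title[Positivity for generalized quantum cluster algebras]{Positivity in the exchange coefficients\\ for generalized quantum cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cluster monomials of a generalized quantum cluster algebra, of any rank and with any symmetrizer, are quantum theta functions. Their Laurent coefficients are polynomials over $\N$ in the coefficients of the exchange polynomials, in $q-2+q^{-1}$ and in $q^{1/2}+q^{-1/2}$. The same holds for all theta functions. Thus the positivity conjectured by Chekhov and Shapiro, and proved at $q=1$ by Burcroff, Lee and Mou, holds at every real $q>0$. The proof expresses quantum wall-crossing through curves on a punctured torus and uses traces on Hecke algebras.
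\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns positivity for the quantum deformations of the generalized cluster algebras of Chekhov and Shapiro \cite{CS}. In these algebras the mutation in direction $k$ is governed by an exchange polynomial
\[
P_k(u)=1+h_{k,1}u+\dots+h_{k,r_k-1}u^{r_k-1}+u^{r_k}.
\]
We regard the \emph{exchange coefficients} $\bh=(h_{k,s})$ as indeterminates.

In the commutative case, Mou \cite{Mou} extended the scattering diagrams of Gross, Hacking, Keel and Kontsevich \cite{GHKK} to this setting. He proved that cluster monomials are theta functions, and that they are positive in the coefficients of the linear factors of the $P_k$. Positivity in the exchange coefficients themselves is a stronger property, just as positivity in elementary symmetric functions is stronger than positivity in monomials. It was conjectured in \cite{CS} and proved by Burcroff, Lee and Mou \cite{BLM}.

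We prove a quantum version of the stronger property, with no hypothesis on the exchange matrix or on the degrees $r_k$. The proof does not use \cite{BLM}.

\subsection{Cluster monomials}
Put $v=q^{1/2}$ and $z=v-v^{-1}$, so that $z^2=q-2+q^{-1}$. We write $X^m$ for the normalized Laurent monomials of a quantum seed.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
Expand a cluster monomial of a generalized quantum cluster algebra in any seed. The result is a theta function, and the coefficient of each monomial $\bh^\mu X^m$ has the form
\[
A(z^2)+(v+v^{-1})B(z^2),\qquad A,B\in\N[t].
\]
Each of $A$ and $B$ is either zero or has a strictly positive coefficient in every degree from $0$ to its top degree.
\end{theorem}

\begin{corollary}\label{cor:intro}
Let $Y$ be such an expansion.
\begin{enumerate}
\item Each nonzero coefficient of a monomial $\bh^\mu X^m$ in $Y$ is positive at every real $v>0$.
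\item A monomial $\bh^\mu X^m$ occurs in $Y$ if and only if it occurs in the commutative cluster monomial $Y|_{v=1}$.
\item For large $l$, all coefficients of $(1+q)^lY$ lie in $\N[v^{\pm1}][\bh]$.
\end{enumerate}
\end{corollary}

Bai, Chen, Ding and Xu \cite[Section 3]{BCDX2} conjectured, for palindromic $P_k$, that (3) holds with $l=0$. Their conjecture contains the positivity conjecture for skew-symmetrizable quantum cluster algebras. We do not prove it.

\subsection{Scattering diagrams}
Theorem \ref{thm:intro} follows from a result on quantum scattering diagrams, in which the $P_k$ may be arbitrary power series with constant term $1$.

\begin{theorem}[Theorems \ref{thm:walls} and \ref{thm:theta}]\label{thm:intro2}
The coefficients of all wall-crossings, and of all theta functions in all chambers, have the form described in Theorem \ref{thm:intro}. The structure constants of the theta basis lie in $\N[v^{\pm1},z^2][\bh]$.
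\end{theorem}

Setting $v=1$ gives the positivity of theta functions in \cite{BLM}. Substituting further $P_k=\prod_j(1+p_{k,j}u)$ gives the positivity in \cite{Mou}. In Theorem \ref{thm:intro2} one cannot ask for coefficients in $\N[v^{\pm1}][\bh]$; see Section \ref{sec:more}.

The main work is in rank two. We lift the wall-crossing problem to the Goldman Lie algebra of a punctured torus. The logarithm of a wall-crossing function then becomes a sum over closed curves, and $q$ appears only in an explicit weight of each curve. We regroup this sum according to the curves that are not proper powers. Each of them carries a power series, which a Hecke algebra trace shows to be positive in $\bh$. The remaining negative terms come from multiple covers. For a simple curve they disappear on exponentiating. For any other curve they are outweighed by the terms that its self-intersections produce.

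\subsection{Relations to other works}
Quantum cluster algebras are due to Berenstein and Zelevinsky \cite{BZ}. Their generalized version was defined in \cite{BCDX1}, and its Laurent phenomenon was proved in \cite{BCDX2}. The corresponding quantum dilogarithms were introduced by Nakanishi \cite{Nak}. Commutative generalized theta functions were also constructed in \cite{CKM}.

For binomial exchange relations and skew-symmetric matrices, positivity over $\N[v^{\pm1}]$ was proved by Davison \cite{Dav} for cluster monomials and by Davison and Mandel \cite{DM} for theta functions. Tang treated skew-symmetrizable algebras of rank three \cite{Tang1}, and rank two greedy elements under a divisibility condition \cite{Tang2}. For polynomial exchange relations, Rupel \cite{Rup} obtained positivity of quantum cluster variables in rank two from noncommutative Kontsevich automorphisms. Our use of the free group on two generators is in the same spirit.

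The formalism of Section \ref{sec:sd} and the reduction to rank two follow \cite{KS,GHKK}. The Lie algebra of curves is Goldman's \cite{Gol}, and its action on based loops is due to Kawazumi and Kuno \cite{KK}. The sum over trees combines the use of square-zero parameters in \cite{GPS} with the Harder--Narasimhan recursion of \cite{Rei}. Our state sums resemble Turaev's skein coproduct \cite{Tur}, and ordering strands by their itineraries goes back to Lorenz links \cite{BW}.

\section{Preliminaries}

We write $\{k\}=v^k-v^{-k}$, $[k]=\{k\}/z$ and $[x]_+=\max(x,0)$. A bar denotes the substitution $v\mapsto v^{-1}$.

\subsection{A semiring}
Let $\cC_0$ consist of $0$ and the polynomials $a_0+a_1z^2+\dots+a_gz^{2g}$ with all $a_j\in\Q_{>0}$. Thus $\cC_0\setminus\{0\}=\Q_{>0}+z^2\cC_0$. Put
\[
\cC=\cC_0+[2]\,\cC_0,\qquad \cC_\Z=\cC\cap\Z[v^{\pm1}].
\]
These are semirings, because $[2]^2=4+z^2$. The elements of $\cC_\Z$ are exactly those described in Theorem \ref{thm:intro}. We call an element of $\cC_\Z[\bh]$ \emph{positive}. A sum of positive elements vanishes only if every summand does.

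\begin{lemma}\label{lem:cone}
\begin{enumerate}
\item Every bar-invariant element of $\Q_{\ge0}[v^{\pm1}]$ lies in $\cC$.
\item The substitution $v\mapsto v^e$, for $e\ge1$, preserves $\cC$.
\item For integers $x_0<x_1<\dots<x_{2p}$ we have $\sum_i(-1)^i(q^{x_i}+q^{-x_i})\in\cC_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t_x=q^x+q^{-x}$. For $x\ge0$ we have $t_{x+1}-t_x=z^2(1+t_1+\dots+t_x)$. By induction, $t_x\in\cC_0$ and $t_{x+1}-t_x\in z^2\cC_0$. Together with
\[
v^{2x+1}+v^{-2x-1}=[2](t_x-t_{x-1}+\dots\mp t_1\pm1),
\]
this gives (1). The substitution in (2) sends $z^2$ into $z^2\cC_0$ and $[2]$ into $\cC$, so (2) follows by induction on the degree.

For (3), pair each odd index $i$ with $i+1$ if $x_i\ge0$, and with $i-1$ otherwise. These pairs are disjoint, and each contributes an element of $z^2\cC_0$. One term $t_x$ remains.
\end{proof}

\subsection{Quantum tori}
Let $L$ be a lattice with a skew-symmetric form $\omega\colon L\times L\to\Z$. The quantum torus $\cT$ is the $\Q(v)[\bh]$-algebra with basis $X^m$, $m\in L$, and product $X^aX^b=v^{\omega(a,b)}X^{a+b}$. For a power series $\Psi$ with constant term $1$,
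\begin{equation}\label{eq:ad}
\Ad\Psi(X^\gamma)\,(X^m)=\sum_{j\ge0}\Bigl([u^j]\frac{\Psi(v^bu)}{\Psi(v^{-b}u)}\Bigr)X^{m+j\gamma},\qquad b=\omega(\gamma,m).
\end{equation}
Replacing $(\Psi,m)$ by $(\Psi^{-1},-m)$ does not change these coefficients.

Given $P=\exp\sum_{s\ge1}c_su^s$ and $d\ge1$, put
\[
\Psi_{P,d}(u)=\exp\sum_{s\ge1}\frac{c_s}{\{ds\}}u^s .
\]
For $\Psi=\Psi_{P,d}$ and $b=\pm ld$ with $l\geq 0$, the quotient in \eqref{eq:ad} is $\Pi_l^{\pm1}$, where
\begin{equation}\label{eq:Pi}
\Pi_l(u)=\prod_{j=1}^lP(v^{(2j-l-1)d}u).
\end{equation}
By Lemma \ref{lem:cone}(1), the coefficients of $\Pi_l$ are polynomials over $\cC_\Z$ in those of $P$.

\subsection{Hecke algebras}
Let $\cH_A$ be the Hecke algebra of the symmetric group $S_A$, with relations $T_s^2=1+zT_s$, standard basis $T_y$ and irreducible characters $\ch^\lambda$. For a partition $\mu$ of $A$, let $T_\mu$ be the basis element of a Coxeter element of $\prod_jS_{\mu_j}$. Let $s_\lambda$ and $p_d$ be the Schur functions and the power sums. We use two known facts.

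\begin{theorem}[Geck--Pfeiffer \cite{GP}, Ram \cite{Ram}]\label{thm:hecke}
\begin{enumerate}
\item Modulo commutators, each $T_y$ is a linear combination of the $T_\mu$ with coefficients in $\N[z]$.
\item Define $h_s$ by $1+\sum_{s\ge1}h_su^s=\exp\sum_{d\ge1}\{d\}p_du^d/d$. Then
$\sum_\lambda\ch^\lambda(T_\mu)s_\lambda=\prod_j(h_{\mu_j}/z)$.
\end{enumerate}
Hence $\sum_\lambda\ch^\lambda(T_y)s_\lambda\in\N[z^{\pm1}][h_1,h_2,\dots]$ for every $y$.
\end{theorem}

\section{Seeds and scattering diagrams}\label{sec:sd}

\subsection{Generalized quantum cluster algebras}

\begin{definition}
A \emph{seed} $\bs$ in $(L,\omega)$ consists of a basis $(e_i)$ of $L$, vectors $w_k=\sum_i\beta_{ik}e_i\in L$ for the mutable indices $k=1,\dots,n$, and exchange polynomials $P_k$ of degrees $r_k$ as in the introduction. We require $\omega(w_k,e_i)=d_k\delta_{ik}$ with $d_k>0$. The exchange matrix is $(r_k\beta_{ik})$.

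The \emph{mutation} $\bs'=\mu_k(\bs)$ is given by
\[
e_k'=-e_k+r_k\sum_i[-\beta_{ik}]_+e_i,\qquad w_k'=-w_k,\qquad P_k'(u)=u^{r_k}P_k(u^{-1}),
\]
and by $e_j'=e_j$, $w_j'=w_j+r_k[\beta_{kj}]_+w_k$ and $P_j'=P_j$ for $j\ne k$.
\end{definition}

Put $\Psi_k=\Psi_{P_k,d_k}(X^{w_k})$. The torus of $\bs'$ is embedded in the skew field of fractions of the torus of $\bs$ by $\mu_k^*=\Ad\Psi_k^{-1}$. By \eqref{eq:ad}, this map fixes $X^{e_i}$ for $i\ne k$, and
\[
\mu_k^*(X^{e_k'})=\sum_{s=0}^{r_k}h_{k,s}X^{e_k'+sw_k},\qquad h_{k,0}=h_{k,r_k}=1.
\]
This is the exchange relation of \cite{BCDX1,BCDX2}, where the $P_k$ are specialized to palindromic polynomials. A \emph{cluster monomial} is the image, under a composite of such maps, of a monomial $X^m$ whose mutable exponents are nonnegative.

\subsection{Scattering diagrams}
In this subsection and the next we allow more general \emph{scattering data}. They consist of linearly independent vectors $w_1,\dots,w_n\in L$, positive integers $d_k$ with $\omega(w_k,L)\subset d_k\Z$, and power series $P_k=1+\sum_{s\ge1}h_{k,s}u^s$. Each $h_{k,s}$ is an indeterminate, $0$ or $1$.

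Let $N=\bigoplus\Z w_k$ and $N^+=\sum\N w_k\setminus\{0\}$, graded by $\deg w_k=1$. Let $G$ be the group of series $1+\sum_{\gamma\in N^+}c_\gamma X^\gamma$. For $\theta\in\Hom(N,\R)$, each $g\in G$ factors uniquely as
\[
g=g_+^\theta\, g_0^\theta\, g_-^\theta,
\]
where the nonconstant terms of the three factors have $\theta>0$, $\theta=0$ and $\theta<0$ respectively. For $m\in L$ we put $\theta_m=\omega(-,m)\in\Hom(N,\R)$.

Every coefficient that we consider can be computed modulo terms of large degree. The factorization is then constant on the faces of a finite arrangement of hyperplanes $\gamma^\perp$. The words \emph{generic} and \emph{near} refer to this arrangement. The elements $g_0^\theta$, for $\theta$ generic in some $\gamma^\perp$, are the wall-crossings of a consistent scattering diagram. They are supported on the ray of $\gamma$.

Let $\theta$ lie in a face of codimension two, called a \emph{joint}. Then $g_0^\theta$ is supported on rays $\gamma_1,\dots,\gamma_r$ in a plane, listed in angular order. It has two factorizations into elements supported on these rays:
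\begin{equation}\label{eq:joint}
g_0^\theta=\Phi_1\cdots\Phi_r=\Phi_r'\cdots\Phi_1'.
\end{equation}
The elements $\Phi_i$ and $\Phi_i'$ are the wall-crossings in $\gamma_i^\perp$ on the two sides of the joint. If $\omega$ vanishes on the plane, then $\Phi_i=\Phi_i'$. Otherwise we number the rays so that $\omega(\gamma_i,\gamma_j)>0$ for $i<j$. Then $\Phi_i$ is attached to $\theta+\epsilon\theta_{\gamma_i}$, and $\Phi_i'$ to $\theta-\epsilon\theta_{\gamma_i}$, for small $\epsilon>0$.

For $\gamma\in N^+$, let $\iota_\gamma(g)$ be the coefficient of $X^\gamma$ in $g_0^\theta$, for generic $\theta\in\gamma^\perp$ near $\theta_\gamma$. This is well defined, because $\omega$ vanishes on the plane of any joint in $\gamma^\perp$ whose closure contains $\theta_\gamma$. Moreover, $\iota_\gamma(g)$ equals $c_\gamma$ plus a linear combination of products $c_{\gamma'}c_{\gamma''}\cdots$ of at least two factors, with $\gamma'+\gamma''+\dots=\gamma$. So the values $\iota_\gamma(g)$ can be prescribed freely, and they determine $g$.

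\begin{definition}[cf.\ \cite{KS}, {\cite[Theorem 1.21]{GHKK}}]
The \emph{scattering diagram} of the data is given by the element $g=g_\bs$ such that $\iota_{sw_k}(g)$ is the coefficient of $X^{sw_k}$ in $\Psi_k$, and all other $\iota_\gamma(g)$ vanish.
\end{definition}

\subsection{Theta functions}
Let $\widehat\cT$ be the algebra of series supported on finitely many translates of $N^+\cup\{0\}$. For $Y\in\widehat\cT$ and generic $\theta$, put $Y^\theta=\Ad(g_-^\theta)Y$. Then $Y^\theta=Y$ if $\theta$ is positive on $N^+$. When $\theta(\gamma)$ changes from positive to negative across a wall, $Y^\theta$ is conjugated by the wall-crossing.

Let $\pr_m(Y)$ be the coefficient of $X^m$ in $Y^\theta$, for generic $\theta$ near $\theta_m$. By \eqref{eq:ad}, a wall with $\omega(\gamma,m)=0$ does not change this coefficient, so it is well defined. It equals the coefficient of $X^m$ in $Y$ plus a linear combination of the coefficients at $m-N^+$. Thus the $\pr_m(Y)$ determine $Y$, and the following definition makes sense.

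\begin{definition}
The \emph{theta function} $\vartheta_m$ is the element of $\widehat\cT$ with $\pr_{m'}(\vartheta_m)=\delta_{m,m'}$ for all $m'\in L$.
\end{definition}

Every $Y\in\widehat\cT$ equals $\sum_m\pr_m(Y)\vartheta_m$. Write $\vartheta_m^\theta=\sum c_{m'}(\theta)X^{m'}$. Then $c_m=1$, and the other exponents lie in $m+N^+$. For $m'\ne m$, follow the ray $\theta(t)=\theta+t\theta_{m'}$, which we may assume to avoid the joints. The coefficient $c_{m'}$ vanishes for large $t$. Adding up its jumps gives
\begin{equation}\label{eq:broken}
c_{m'}(\theta)=\sum_{t>0}\ \sum_{\gamma\in N^+\cap\,\theta(t)^\perp}c_{m'-\gamma}(\theta(t+\epsilon))\cdot[X^{m'}]\Ad\bigl(g_0^{\theta(t)}\bigr)^{\sgn\omega(\gamma,m')}X^{m'-\gamma}.
\end{equation}
Iterating \eqref{eq:broken} yields the usual sum over broken lines.

\begin{lemma}\label{lem:initial}
If $\omega(w_k,m)\ge0$ for all $k$, then $\vartheta_m=X^m$.
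\end{lemma}

\begin{proof}
We show by induction on the degree of $a\in N^+$ that $c_{m+a}(\theta)\ne0$ implies $\theta(a)\le0$. By \eqref{eq:broken} and induction, some $\theta(t)$ with $t>0$ is nonpositive on $a$. Its value on $a$ is $\theta(a)+t\omega(a,m)\ge\theta(a)$. Now take $\theta$ positive on $N^+$.
\end{proof}

\subsection{Mutation invariance}\label{sec:mut}
Let $\bs$ be a seed and $\bs'=\mu_k(\bs)$. Write $w=w_k$, $\Psi=\Psi_k$ and $\Psi'=\Psi_k'$. The shear
\[
\tau(m)=m+r_k\,\frac{\omega(w,m)}{d_k}\,w
\]
preserves $\omega$, so it acts on $\cT$. Since $P_k'$ is the reverse of $P_k$, formulas \eqref{eq:ad} and \eqref{eq:Pi} give an identity of automorphisms of the skew field:
\begin{equation}\label{eq:shear}
\Ad\Psi'\circ\Ad\Psi=\tau .
\end{equation}
Let $K_\pm$ be the semigroup of all $\sum n_jw_j\in N^+$ with $n_k\le r_k\sum_{j\ne k}n_j[\pm\beta_{kj}]_+$. Both $K_+$ and $\tau(K_-)$ lie in the positive cone of $\bs'$.

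\begin{proposition}[cf.\ {\cite[Theorem 1.24]{GHKK}}]\label{prop:mut}
Write $g_\bs=\Psi A=B\Psi$. Then $A-1$ is supported on $K_-$, $B-1$ is supported on $K_+$, and
\[
g_{\bs'}=\Psi'B=\tau(A)\Psi'.
\]
\end{proposition}

\begin{proof}
The part of $g_\bs$ supported on $\N w$ is $\Psi$, so $A-1$ and $B-1$ have no terms there. If $\theta(w)>0$ then $g_0^\theta=A_0^\theta$, and if $\theta(w)<0$ then $g_0^\theta=B_0^\theta$. Hence, for $\gamma\notin\Z w$,
\begin{equation}\label{eq:iota}
\iota_\gamma(g_\bs)=\iota_\gamma(A)\ \text{ if }\omega(w,\gamma)\ge0,\qquad
\iota_\gamma(g_\bs)=\iota_\gamma(B)\ \text{ if }\omega(w,\gamma)\le0.
\end{equation}

We prove the statements on supports for each coset $\sum_{j\ne k}n_jw_j+\Z w$, by induction on $\sum_{j\ne k}n_j$. Put $l=\sum_jn_j\beta_{kj}$, so that $\omega(w,-)=ld_k$ on the coset. Suppose $l\ge0$, and let $\gamma\notin K_-$ lie in the coset. Then $\iota_\gamma(A)=0$. By induction, the products of lower coefficients occurring in $\iota_\gamma(A)$ vanish. So $X^\gamma$ does not occur in $A$. On this coset, $B=\Ad\Psi(A)$ arises from $A$ by multiplication with the polynomial $\Pi_l$ of degree $r_kl$. It is therefore supported on $K_+$. The case $l\le0$ is symmetric.

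Applying \eqref{eq:shear} to each coset gives $\Psi'B=\tau(A)\Psi'$. Call this element $g'$. As in \eqref{eq:iota}, for $\gamma\notin\Z w$ we have $\iota_\gamma(g')=\iota_\gamma(B)$ if $\omega(w,\gamma)\le0$, and $\iota_{\tau\gamma}(g')=\iota_\gamma(A)$ if $\omega(w,\gamma)\ge0$. The piecewise linear map appearing here sends $w_j$ to $w_j'$ for $j\ne k$. Hence $g'=g_{\bs'}$.
\end{proof}

\section{The quantum tropical vertex}\label{sec:two}

In this section $L=\Z^2$ and $\omega=\det$. Let $\gamma_1,\dots,\gamma_r$, with $r\geq2$, be primitive vectors such that $\det(\gamma_i,\gamma_j)>0$ for $i<j$. Put
\[
P_i=1+\sum_{s\ge1}h_{i,s}u^s=\exp\sum_{d\ge1}c_{i,d}u^d,\qquad \Psi_i=\Psi_{P_i,1}(X^{\gamma_i}),
\]
where the $h_{i,s}$ are independent indeterminates. The product $\Psi_1\cdots\Psi_r$ has a unique factorization in the opposite angular order. Its factors are elements $\Psi_{f_\gamma,1}(X^\gamma)$, with $\gamma$ primitive in the cone spanned by the $\gamma_i$.

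\begin{theorem}\label{thm:two}
Every coefficient of every $f_\gamma$ is positive.
\end{theorem}

The proof takes up this section. We begin with two formal properties.

\begin{lemma}\label{lem:formal}
The coefficients of $f_\gamma$ are bar-invariant and lie in $\Z[v^{\pm1}][\bh]$.
\end{lemma}

\begin{proof}
Compose the anti-involution $v\mapsto v^{-1}$, $X^a\mapsto X^a$ with inversion. The result is a group automorphism sending $\Psi_{f,1}$ to $\Psi_{\bar f,1}$. It fixes each $\Psi_i$, so it fixes each factor.

By \eqref{eq:ad}, the operator $\Ad(\Psi_1\cdots\Psi_r)$ is unitriangular, with matrix entries in $\Z[v^{\pm1}][\bh]$. It factors uniquely, in a prescribed order, into three unitriangular operators that respectively raise, preserve and lower $\det(\gamma,-)$ on exponents. The recursion that computes them involves no division. The middle factor is $\Ad\Psi_{f_\gamma,1}(X^\gamma)$, and its entries include the coefficients of $f_\gamma$.
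\end{proof}

\subsection{Curves on the punctured torus}
Let $\Sigma$ be $\R^2/\Z^2$ with the point $(\frac12,\frac12)$ removed. For primitive $\gamma$, the cylinder $\R^2/\Z\gamma$ has the \emph{height} function $H=\det(\gamma,-)$. Its deck group over the torus is $\Z$, acting by shifts of the height. Number its punctures $p_j$ so that $H(p_j)=H(p_0)+j$.

Consider a $1$-cycle $\alpha$ on the punctured cylinder with class $k\gamma$ in the torus, where $k\ge1$. Let $\nu_j$ be its intersection number with a path from $p_j$ to the upper end. Thus $\nu_j=k$ for $j\ll0$ and $\nu_j=0$ for $j\gg0$. Put
\begin{equation}\label{eq:chi}
\delta_j=\nu_j-\nu_{j+1},\qquad J=\sum_jj\delta_j,\qquad \chi(\alpha)=\sum_j\delta_j\,q^{kj-J}.
\end{equation}
The weight $\chi(\alpha)$ depends only on the homology class of $\alpha$ and is invariant under shifts. So it is defined for a closed curve $\alpha$ on $\Sigma$ of class $k\gamma$, and we set
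\[
\widehat\alpha=\frac{\chi(\alpha)}{\{k\}}X^{k\gamma}.
\]
A closed geodesic traversed $k$ times has $\chi=k$.

\begin{lemma}\label{lem:goldman}
Let $\alpha,\beta$ be transverse closed curves on $\Sigma$ whose classes are nonzero and have nonzero sum. Then
\[
[\widehat\alpha,\widehat\beta]=\sum_{p\in\alpha\cap\beta}\epsilon_p\,\widehat{\alpha*_p\beta},
\]
where $\epsilon_p$ is the sign of the intersection and $\alpha*_p\beta$ is the oriented smoothing at $p$.
\end{lemma}

\begin{proof}
Enlarge the puncture to a small disc, and take a base point on the southwest side of its boundary. Let $\nabla_\alpha$ send a based loop to the signed sum of the loops obtained by inserting $\alpha$ at one intersection point. By \cite[Section 3]{KK}, $\nabla_\alpha$ is a derivation of the group algebra of $\pi_1(\Sigma)$, and $[\nabla_\alpha,\nabla_\beta]=\sum_p\epsilon_p\nabla_{\alpha*_p\beta}$.

Send the horizontal and vertical generators to $x=X^{(1,0)}$ and $y=X^{(0,1)}$. This presents $\cT$ as the quotient of the group algebra in which the boundary loop is set equal to $q^{\pm1}$. Since $\nabla_\alpha$ kills the boundary loop, it descends to $\cT$. Let $a=(a_1,a_2)=k\gamma$ be the class of $\alpha$. We show that $\nabla_\alpha$ is the commutator with $v^{a_2-a_1}\widehat\alpha$. This suffices, because $a\mapsto v^{a_2-a_1}$ is a character and no nonconstant monomial is central.

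Represent $\alpha$ by a lattice path, so that the punctures are the centers of the unit squares. Put $\bar H=k^{-1}\oint_\alpha H\,d\xi$, where $\xi$ is any linear form with $\xi(\gamma)=1$. We claim that
\[
k\bar H=\sum_j\delta_j\bigl(H(p_j)+\tfrac12\bigr).
\]
Both sides are additive in the $1$-cycle $\alpha$, and both increase by $1$ when one $\nu_j$ does. So it is enough to check the boundary of the union of the squares with $j\le0$. There the claim follows from the half-turn exchanging $p_0$ and $p_1$. Consequently, as a series in $v^{-1}$,
\[
S:=\sum_j\nu_j\,q^{k(H(p_j)-\bar H)}=\sum_j\nu_j\,q^{kj-J-k/2}=\frac{\chi(\alpha)}{\{k\}}.
\]

The image in $\cT$ of a lattice path of class $a$ is $X^a$ times $q$ to the signed area between the path and its chord. So $\alpha$, read from its lattice point $p$, has image $\alpha_p=q^{k(H(p)-\bar H)}X^a$. Now $\nabla_\alpha(y)=y\sum\pm\alpha_p$. The sum is over the horizontal steps of $\alpha$, the point $p$ is the left end of the step, and the sign is $+$ for a step to the right. As a chain, $\alpha$ is the sum of the clockwise boundaries of the squares with multiplicities $\nu_j$. Collecting the top and bottom edge of each square gives
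\[
\nabla_\alpha(y)=(q^{a_1}-1)\,v^{a_2-a_1}S\,yX^a .
\]
The vertical steps give $\nabla_\alpha(x)=(q^{-a_2}-1)\,v^{a_2-a_1}S\,xX^a$ in the same way. These are the required commutators.
\end{proof}

\subsection{A sum over trees}
Fix $\gamma$ from now on, and a linear form $\xi$ that is positive on all $\gamma_i$. Choose closed geodesics $\ell_i\subset\Sigma$ of classes $\gamma_i$, no three of them concurrent. We call them \emph{legs}. Their union is an oriented graph $\Gamma$. Let $\widetilde\Gamma$ be its preimage in the cylinder. All curves below are drawn so that $\xi$ increases along them, which gives a meaning to left and right. At a vertex, the leg of smaller index enters on the left and leaves on the right.

A \emph{particle} $a$ of degree $d(a)$ on the leg $\ell_{i(a)}$ is a closed curve that runs $d(a)$ times around a thin band along that leg. It consists of parallel strands, joined by a cyclic permutation away from the vertices. A \emph{collection} $I$ is a finite ordered list $I_i$ of particles for each leg, drawn side by side in disjoint bands. Its class is $[I]=\sum_ad(a)\gamma_{i(a)}$. For a function $F$ of collections we write
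\[
\sideset{}{^*}\sum_IF(I)=\sum_I\ \prod_i\frac1{|I_i|!}\ \prod_{a\in I}\frac{c_{i(a),d(a)}}{d(a)}\cdot F(I).
\]

A \emph{crossing} is an intersection point of particles on different legs. Its \emph{first} strand is the one on the leg of smaller index. We regard the crossing as an arrow from the particle of the first strand to that of the second. A \emph{tree} $\sT$ on $I$ is a set of crossings that forms a spanning tree on the set $I$. Smoothing these crossings gives a single closed curve $\partial\sT$.

Suppose $[I]\in\N\gamma$, and choose a root in $I$. Deleting an arrow of $\sT$ leaves a tail side and a head side. Let $\St(I)$ be the set of trees in which, for every arrow, the class of the head side has $H\ge0$, with equality only if the root is on the tail side.

\begin{lemma}\label{lem:trees}
$\displaystyle\log f_\gamma=\sum_{k\ge1}u^k\sideset{}{^*}\sum_{[I]=k\gamma}\ \sum_{\sT\in\St(I)}\chi(\partial\sT)$.
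\end{lemma}

\begin{proof}
We have $\log\Psi_i=\sum_d(c_{i,d}/d)\,\widehat{a_{i,d}}$, where $a_{i,d}$ is a particle of degree $d$ on $\ell_i$. Replace $\Psi_i$ by $\prod_{a\in I_i}(1+\epsilon_a\widehat a)$, with commuting parameters $\epsilon_a$ of square zero. By Taylor's formula, it suffices to show that the coefficient of $\prod_a\epsilon_a$ in the logarithm of the $\gamma$-factor is $\sum_{\sT\in\St(I)}\widehat{\partial\sT}$.

Consider the associative algebra whose basis is the set of forests on subsets of $I$. The product of two forests is zero if they share a particle. Otherwise it is the sum of all forests obtained from their union by adding arrows from the first to the second. The trees span a Lie subalgebra $\mathfrak t$. By Lemma \ref{lem:goldman}, the map $\sT\mapsto\widehat{\partial\sT}\prod_{a\in\sT}\epsilon_a$ is a Lie homomorphism on $\mathfrak t$. The product of the elements $1+a$, in the order of the legs, is the sum of all forests.

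Perturb $H$ to an additive function $H'$ on subsets of $I$: add a small $\epsilon>0$ for each particle other than the root, and impose $H'(I)=0$. Then $H'$ vanishes on no proper nonempty subset. Define the slope of a subset as $H'/\xi$. Call a forest \emph{semistable} if every nonempty subset closed under successors has at least the slope of the forest. By the Harder--Narasimhan filtration, a forest splits uniquely into semistable forests of decreasing slopes, with all remaining arrows going from earlier to later parts. Thus
\[
\prod_a(1+a)=\prod_{\lambda\text{ decreasing}}S_\lambda,
\]
where $S_\lambda-1$ is the sum of the semistable forests of slope $\lambda$. By uniqueness of ordered factorizations, each $S_\lambda$ lies in $\exp\mathfrak t$. Moreover $\log S_0=S_0-1=\sum_{\sT\in\St(I)}\sT$.

Now apply the homomorphism. The factors with $\lambda$ close to $0$ become commuting series in $X^\gamma$, and their product is the $\gamma$-factor. Among their logarithms, only that of $S_0$ involves all of $I$.
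\end{proof}

\subsection{Prime cycles}
A \emph{prime cycle} is a closed oriented edge path in $\widetilde\Gamma$, up to rotation, that is not a proper power. We write $\sigma[j]$ for the shifts of a prime cycle $\sigma$.

A \emph{run} of two closed paths is a maximal stretch along which they travel together. Formally, it is a component of their fiber product over $\widetilde\Gamma$. A run is either closed or finite, and a finite run may be a single vertex. A finite run is \emph{transverse} if the path that enters it on the left leaves it on the right. Two closed curves on a cylinder have intersection number zero, so the number of transverse runs is even. For prime cycles $\sigma,\sigma'$, possibly equal, we denote this number by $2\langle\sigma,\sigma'\rangle$. The pairing is symmetric, invariant under simultaneous shifts, and takes values in $\N$.

A \emph{state} of a collection $I$ is a set of smoothed crossings, together with a closed lift to the cylinder of each resulting curve. Near a vertex of $\Gamma$, each piece of strand then has a \emph{position}, which is a vertex of $\widetilde\Gamma$. It also has a \emph{past}, which is the backward infinite edge path ending at that position. We order the pasts over a vertex of $\Gamma$ first by the heights of their positions. Of two pasts with the same position, the larger is the one that enters their common final part from the left. Extending along an edge preserves this order.

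At a crossing, let $\lambda$ and $\lambda'$ be the pasts arriving along the first and the second strand. The crossing is a \emph{tie} if their positions agree.

A \emph{weak tree} is a state whose smoothed crossings form a tree and satisfy $\lambda\le\lambda'$. It is \emph{strict} if all these inequalities are strict. Choose a root in $I$. Let $a_{\sigma,n}(I)$ be the number of weak trees whose lifted curve follows $\sigma^n$ and whose arrows with $\lambda=\lambda'$ point away from the root. The next proof shows that the root does not matter. Put
\[
a_{\sigma,n}=\sideset{}{^*}\sum_Ia_{\sigma,n}(I),\qquad F_\sigma(u)=\exp\sum_{n\ge1}n\,a_{\sigma,n}u^n .
\]
These series do not involve $q$.

Let $\bn=\sum n_\sigma\sigma$ be a nonzero formal $\N$-linear combination of prime cycles, of class $k(\bn)\gamma$. Define
\begin{equation}\label{eq:W}
W(\bn)=\sum_{p\ge1}\frac1{p!}\sum_{n_1\sigma_1+\dots+n_p\sigma_p=\bn}\ \prod_{j=1}^pa_{\sigma_j,n_j}\ \sum_{\mathsf S}\ \prod_{ij\in\mathsf S}n_in_j\langle\sigma_i,\sigma_j\rangle,
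\end{equation}
where all $n_j\ge1$ and $\mathsf S$ runs over the trees with vertex set $\{1,\dots,p\}$.

\begin{proposition}\label{prop:regroup}
We have $\log f_\gamma=\sum_\bn W(\bn)\chi(\bn)u^{k(\bn)}$, where $\bn$ is taken modulo shifts.
\end{proposition}

\begin{proof}
\emph{Step 1: two state sums.} Give each crossing of a state a weight in two ways.
\begin{enumerate}
\item A smoothed crossing has weight $z$ if $\lambda<\lambda'$ and it is not a tie, and weight $0$ otherwise. An unsmoothed tie has weight $v$.
\item A smoothed crossing has weight $z$ if $\lambda<\lambda'$, and weight $0$ otherwise. An unsmoothed tie has weight $v$ if $\lambda\ge\lambda'$, and weight $v^{-1}$ if $\lambda<\lambda'$.
\end{enumerate}
All other crossings have weight $1$. Let $Z_1(I)$ and $Z_2(I)$ be the resulting generating functions of states, graded by the class of the state in $H_1(\widetilde\Gamma)$. Each class contains finitely many states. We claim that $Z_1=Z_2$.

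Fix the positions of all pieces of strand. This determines which crossings other than ties are smoothed. Suppose that there are $b$ ties. We must show that their weights (2), summed over all ways to smooth some of them, add up to $v^b$. We may take $v>1$ real.

Declare each tie \emph{active} independently with probability $1-v^{-2}$. Look for an assignment of pasts, with the given positions, that obeys the following rules. Along an edge, pasts are extended. At an active tie, the outgoing first strand receives $\max(\lambda,\lambda')$ and the outgoing second strand receives $\min(\lambda,\lambda')$. At an inactive tie, the pasts go straight on. At the other crossings they follow the prescribed smoothing.

Give two pasts with the same position the distance $2^{-l}$, where $l$ is the length of their common final part. This metric is complete. The maps $\max$ and $\min$ do not increase the supremum distance, and extension halves it. By the contraction principle there is exactly one assignment. It is the state in which the active ties with $\lambda<\lambda'$ are smoothed.

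Consider a state whose smoothed ties all have $\lambda<\lambda'$. It arises exactly when these ties are active and its other ties with $\lambda<\lambda'$ are inactive. The probability of this event is $v^{-b}$ times the product of the weights (2) of the ties. The probabilities add up to $1$, which proves the claim.

\emph{Step 2: the leading connected term.} Put $v=e^{\hbar/2}$, so that $z=\hbar+O(\hbar^2)$. Write the weight $v^\varepsilon$ of each unsmoothed crossing as $1+(v^\varepsilon-1)$, and expand. Each term defines a graph on $I$, whose edges are the smoothed crossings and the crossings at which $v^\varepsilon-1$ is chosen. The sum factors over the components of this graph. So $Z_j(I)$ is the sum, over set partitions of $I$, of products of the connected parts. Therefore the connected parts of $Z_1$ and $Z_2$ agree.

Take their coefficients of $\hbar^{|I|-1}$. Only trees contribute. The smoothed crossings form lifted trees $\sT_1,\dots,\sT_p$ on the blocks of a partition of $I$. The blocks are joined by a tree $\mathsf S$, whose edge $ij$ has weight
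\[
b_{ij}=\tfrac12\sum\varepsilon ,
\]
the sum being over the ties between $\partial\sT_i$ and $\partial\sT_j$.

\emph{Step 3: the first sum.} For $Z_1$ all $\varepsilon$ equal $1$. The ties are the intersection points of two closed curves on the cylinder, so half of them point from $\sT_i$ to $\sT_j$. Hence $b_{ij}$ counts the ties that point away from the root. Smoothing one such tie for each edge of $\mathsf S$ gives a lifted tree on $I$.

At an arrow of a lifted tree, the height of $\lambda'$ minus the height of $\lambda$ is $H$ of the head side. Indeed, the curve traverses the head side between its arrival along the first strand and its arrival along the second. So we obtain each lift of each tree of $\St(I)$ exactly once.

\emph{Step 4: the second sum.} For $Z_2$ the $\sT_j$ are strict. Let $\partial\sT_j$ follow $\sigma_j^{n_j}$. Each tie between $\partial\sT_i$ and $\partial\sT_j$ lies in one run, and it exchanges left and right.

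In a finite run, the curve that entered on the left has the larger past throughout. So the values of $\varepsilon$ along the run are $+1,-1,+1,\dots$. Their sum is $1$ if the run is transverse and $0$ otherwise. In a closed run the pasts are equal, all $\varepsilon$ equal $1$, and the directions of the arrows alternate. Therefore
\[
b_{ij}=n_in_j\langle\sigma_i,\sigma_j\rangle+\#\{\text{ties from $\sT_i$ to $\sT_j$ with }\lambda=\lambda'\},
\]
and the last number is symmetric in $i$ and $j$.

Expand the product of the $b_{ij}$, and group the blocks that are joined by edges of the second kind. Smoothing a crossing with $\lambda=\lambda'$ changes no past. So the groups are the weak trees counted by $a_{\sigma,n}$, for any choice of roots. The groups are joined by edges of the first kind, whose weights add bilinearly. Applying $\sum^*_I$ gives \eqref{eq:W}.

Finally, $\chi$ depends only on the class in $H_1(\widetilde\Gamma)$, and shifts act freely on nonzero classes. The proposition now follows from Step 3 and Lemma \ref{lem:trees}.
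\end{proof}

\begin{lemma}\label{lem:W}
Put $M_\sigma=\sum_{\sigma'}\langle\sigma,\sigma'\rangle n_{\sigma'}$. Let $\kappa(\bn)$ be the sum, over the trees on the support of $\bn$, of the products of the edge weights $n_\sigma n_{\sigma'}\langle\sigma,\sigma'\rangle$. Then
\[
W(\bn)=\kappa(\bn)\prod_{n_\sigma>0}\frac1{n_\sigma}[u^{n_\sigma}]\frac{F_\sigma^{M_\sigma}-1}{M_\sigma},
\]
where the last fraction means $\log F_\sigma$ if $M_\sigma=0$.
\end{lemma}

\begin{proof}
Fix $(n_j,\sigma_j)_{j\le p}$ in \eqref{eq:W}. Define an operator on $\Q^p$ by $(\Delta x)_i=\sum_j\langle\sigma_i,\sigma_j\rangle n_j(x_i-x_j)$. By the matrix-tree theorem, the sum over $\mathsf S$ equals $\prod n_j/\sum n_j$ times the determinant of $\Delta$ modulo constant vectors.

Let $p_\sigma$ be the number of $j$ with $\sigma_j=\sigma$. On vectors supported on these indices with $\sum n_jx_j=0$, the operator $\Delta$ is the scalar $M_\sigma$. On vectors for which $x_j$ depends only on $\sigma_j$, it is the corresponding operator for the support of $\bn$. So the sum over $\mathsf S$ equals
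\[
\kappa(\bn)\ \prod_jn_j\ \prod_{n_\sigma>0}\frac{M_\sigma^{p_\sigma-1}}{n_\sigma}.
\]
Summing over all decompositions of $\bn$ gives the formula.
\end{proof}

\subsection{Positivity for a prime cycle}
The following is the source of positivity in the exchange coefficients.

\begin{proposition}\label{prop:prime}
The coefficients of $F_\sigma$ lie in $\N[\bh]$.
\end{proposition}

\begin{proof}
Fix $n\ge1$ and a point $o$ of the circle parametrizing $\sigma$, in the interior of an edge. Let $\rho$ be the path that goes $n$ times around $\sigma$, from $o$ to $o$. Order the visits of $\rho$ over each point of $\Gamma$ first by their pasts in $\sigma$, and then by time. This order is preserved along edges. Since $\sigma$ is prime, the visits $o_0<o_1<\dots<o_n$ to $o$ are consecutive in it.

\emph{Step 1: fillings.} Given a collection $I$, add a \emph{probe}. This is a short arc that crosses all strands from left to right at the image of $o$. It is the first strand of its crossings.

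A \emph{filling} labels the pieces of strand by visits, so that along each edge every visit is used exactly once. The probe enters with $o_0$ and leaves with $o_n$. Accordingly, the strands carry $o_1,\dots,o_n$ before the probe and $o_0,\dots,o_{n-1}$ after it, besides the other visits. At a crossing the labels may go straight on, with weight $1$. If the first strand brings the smaller label, they may also follow the smoothing, with weight $z$.

The smoothed diagram of a filling is a single arc that follows $\rho$. So the smoothed crossings connect all particles and the probe, and there are at least $|I|$ of them. Let $\Omega(I)$ be the number of fillings with exactly $|I|$ smoothed crossings. We claim that
\begin{equation}\label{eq:Omega}
\sideset{}{^*}\sum_I\Omega(I)=[u^n]F_\sigma .
\end{equation}

In such a filling the smoothed crossings form a tree. The label of the probe increases from $o_0$ to $o_n$, so it is always some $o_i$. Hence each branch attached to the probe is a lifted tree that follows a power of $\sigma$ and is marked at one passage through $o$. The condition on labels says that the branch is a weak tree and that, at each arrow with equal pasts, the arrival along the first strand comes earlier. This means that these arrows point away from the mark. Conversely, any partition of $I$ into such marked trees, of total exponent $n$, gives one filling: smooth the probe at the marks.

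By Step 4 of the proof of Proposition \ref{prop:regroup}, the number of ways to join given strict trees into a weak tree does not depend on the root. So a block $I'$ carries $n'a_{\sigma,n'}(I')$ marked trees of exponent $n'$. The exponential formula gives \eqref{eq:Omega}.

\emph{Step 2: the Hecke action.} A filling exists only if $\rho$ has the same number $A_i$ of visits over every edge of $\ell_i$, and $I$ has $A_i$ strands on that leg. We assume this.

For a totally ordered set of $A$ labels, consider the module spanned by their arrangements from left to right. Let $T_s$ exchange the entries in places $s$ and $s+1$, and add $z$ times the original arrangement if these entries increase. This is the left regular representation of $\cH_A$. The decreasing arrangement corresponds to $1$, and the arrangements correspond to the basis $T_y$. The operator $T_s$ is exactly our rule at a crossing.

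The crossings near a vertex of $\ell_i\cap\ell_j$ form the positive braid that exchanges two blocks of $A_i$ and $A_j$ strands. This braid intertwines the actions of $\cH_{A_i}\otimes\cH_{A_j}$. The sets of labels on all four edges are prescribed by $\rho$. So the vertex gives a homomorphism between two free $\cH_{A_i}\otimes\cH_{A_j}$-modules of rank one, with matrix entries in $\N[z]$. It is therefore right multiplication by an $\N[z]$-linear combination of elements $T_y\otimes T_{y'}$. In the same way, the probe acts by right multiplication by an $\N[z]$-linear combination of elements $T_y$.

On each leg, replace the permutation that closes up the particles by left multiplication by some $\phi_i\in\cH_{A_i}$. Let $Z(\phi_1,\dots,\phi_r)$ be the resulting weighted sum over labelings. Products of standard basis elements expand over $\N[z]$. Hence $Z$ is a linear combination, with coefficients in $\N[z]$ independent of the $\phi_i$, of products
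\begin{equation}\label{eq:trace}
\prod_i\Tr\bigl(x\mapsto\phi_i\,x\,T_{y_i}\bigr)=\prod_i\sum_{\lambda\vdash A_i}\ch^\lambda(\phi_i)\ch^\lambda(T_{y_i}).
\end{equation}

\emph{Step 3: the limit.} Put $v=e^{\hbar/2}$. Since $\Q S_d$ is semisimple, there is an isomorphism $\Q[[\hbar]]S_d\cong\cH_d$ that is the identity modulo $\hbar$. Let $\phi^{(d)}$ be the image of the $d$-cycle that closes up a particle of degree $d$. For a collection $I$, put $\phi_i^I=\bigotimes_{a\in I_i}\phi^{(d(a))}$. Hecke algebras and symmetric groups have the same branching rules. So $\ch^\lambda(\phi_i^I)$ is the character of $S_{A_i}$ at the cycle type $(d(a))_{a\in I_i}$. Consider
\[
\Xi=\sum_I\ \prod_i\frac1{|I_i|!}\ \prod_{a\in I}\frac{c_{i(a),d(a)}}{\{d(a)\}}\cdot Z(\phi_1^I,\dots,\phi_r^I).
\]
By the classical Frobenius formula, this summation replaces $\ch^\lambda(\phi_i)$ in \eqref{eq:trace} by $s_\lambda$, evaluated at $p_d=d\,c_{i,d}/\{d\}$. Under this evaluation the element $h_s$ of Theorem \ref{thm:hecke} becomes $h_{i,s}$. Hence $\Xi\in\N[z^{\pm1}][\bh]$.

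On the other hand, $\phi_i^I$ only moves labels among the strands of a single particle. So every term of $Z(\phi^I_1,\dots,\phi^I_r)$ still has at least $|I|$ smoothed crossings, and
\[
Z(\phi^I_1,\dots,\phi^I_r)=\hbar^{|I|}\bigl(\Omega(I)+O(\hbar)\bigr).
\]
Since $\{d\}=d\hbar+O(\hbar^2)$, formula \eqref{eq:Omega} shows that $\Xi$ tends to $[u^n]F_\sigma$ as $z\to0$. This limit is the constant term of $\Xi$ in $z$, which lies in $\N[\bh]$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:two}}
Write $\sym c=(c+\bar c)/2$. We first show that
\begin{equation}\label{eq:symchi}
\sym\chi(\bn)\in\cC_0\quad\text{for every }\bn .
\end{equation}
The level line of $\xi$ through a puncture meets the cycles of $\bn$ in exactly $k=k(\bn)$ points, all with the same sign. Hence $0\le\nu_j\le k$. Write $\nu$ as the sum of the indicator functions of the sets $\{j:\nu_j\ge l\}$ for $1\le l\le k$. Each of these sets contains all $j\ll0$ and no $j\gg0$. So it contributes to \eqref{eq:chi} an alternating sum $q^{x_0}-q^{x_1}+\dots+q^{x_{2p}}$ with increasing exponents. Now \eqref{eq:symchi} follows from Lemma \ref{lem:cone}(3).

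For a prime cycle $\sigma$, put $t(\sigma)=\sum_j\langle\sigma,\sigma[j]\rangle$, a finite sum. We split the sum in Proposition \ref{prop:regroup} into three parts.

\textbf{Case 1.} \emph{The support of $\bn$ meets at least two shift orbits.} If some $M_\sigma$ vanishes on the support, then $\kappa(\bn)=0$. Otherwise Lemma \ref{lem:W} and Proposition \ref{prop:prime} apply. In both situations $W(\bn)\in\Q_{\ge0}[\bh]$. This argument works whenever the support has at least two elements.

\textbf{Case 2.} \emph{$\bn$ is supported on the orbit of a prime cycle $\sigma$ with $t(\sigma)=0$.} The projection of $\sigma$ to $\Gamma$ is not a proper power, because any root of it would have its class in $\Z\gamma$ and would lift to a closed path. Draw its passages over each edge side by side, in the left-to-right order of their pasts in $\Gamma$. Two passages have to cross only at the end of a transverse run of $\sigma$ with some $\sigma[j]$, and there is no such run. We obtain a simple closed curve on $\Sigma$ with nonzero class, which is homotopic to a primitive geodesic.

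So $k(\sigma)=1$ and $\chi(d\sigma)=d$. In \eqref{eq:W} only $p=1$ survives. The orbit therefore contributes $\log F_\sigma(u)$.

\textbf{Case 3.} \emph{$\bn$ is supported on the orbit of a prime cycle $\sigma$ with $t=t(\sigma)\ge1$.} Fix $d\ge1$, and consider $\bn=\sum_jn_j\sigma[j]$ with $\sum_jn_j=d$. By \eqref{eq:chi},
\[
\chi(\bn)=\chi(d\sigma)\,\eta(\bn),\qquad \eta(\bn)=\frac1d\sum_jn_j\,q^{k(\sigma)(dj-\sum_iin_i)}.
\]
The reflection $j\mapsto-j$ preserves $W(\bn)$ and sends $\eta$ to $\bar\eta$. So these terms add up to $\chi(d\sigma)Q\,u^{dk(\sigma)}$, where
\[
Q=\sum_\bn W(\bn)+\sum_\bn W(\bn)\bigl(\sym\eta(\bn)-1\bigr).
\]

In the first sum, we may sum \eqref{eq:W} over the relative shift along each edge of $\mathsf S$. This replaces the orbit by a single cycle whose pairing with itself is $t$. The computation of Lemma \ref{lem:W} then gives
\[
\sum_\bn W(\bn)=\frac1{td^2}[u^d]F_\sigma^{\,td}\in\Q_{\ge0}[\bh].
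\]
In the second sum, the term $\bn=d\sigma$ vanishes, because $\eta(d\sigma)=1$. All other terms have $W(\bn)\in\Q_{\ge0}[\bh]$ and $\sym\eta(\bn)-1\in z^2\cC_0$.

By Lemma \ref{lem:W}, each monomial of these $W(\bn)$ occurs in a product of coefficients of $F_\sigma$ of total degree $d$. Since $td\ge d$, it also occurs in $[u^d]F_\sigma^{\,td}$. Hence $Q\in\cC_0[\bh]$.

\medskip
By Lemma \ref{lem:formal}, $\log f_\gamma$ equals its symmetrization. The three cases and \eqref{eq:symchi} give
\[
f_\gamma=\exp(R)\prod_{t(\sigma)=0}F_\sigma(u),\qquad R\in u\,\cC_0[\bh][[u]],
\]
where the product is over finitely many shift orbits. So the coefficients of $f_\gamma$ lie in $\cC_0[\bh]$. They are integral by Lemma \ref{lem:formal}. \qed

\section{Cluster monomials as theta functions}

\subsection{Positivity in any rank}
We return to arbitrary scattering data, with $g=g_\bs$.

\begin{theorem}\label{thm:walls}
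Let $\gamma\in N^+$, let $\theta\in\gamma^\perp$ be generic, and let $m\in L$ satisfy $\omega(\gamma,m)\ge0$. Then the coefficient of $X^{m+\gamma}$ in $\Ad(g_0^\theta)X^m$ is positive.
\end{theorem}

\begin{proof}
We use induction on the degree of $\gamma$. Follow the ray $\theta+t\theta_\gamma$ inside $\gamma^\perp$. After moving $\theta$ within its face, the ray meets faces of higher codimension only in finitely many joints. The form $\omega$ is nonzero on their planes, since the other joints are parallel to $\theta_\gamma$. For large $t$ the wall-crossing is $1$ or some $\Psi_k$, and the statement follows from \eqref{eq:Pi}.

It remains to pass one joint as $t$ decreases. In the notation of \eqref{eq:joint}, this replaces $\Phi_i$ by $\Phi_i'$, where $\gamma$ lies on the ray of $\gamma_i$.

Let $L_0\subset L$ be generated by $m$ and by the vectors of $N$ in the plane of the joint. It has rank at most three. So its quotient by the kernel of $\omega|_{L_0}$ is $\Z^2$, with the form $e\det$ for some $e\ge1$. The plane maps injectively to the quotient. Let $\bar\gamma_j\in\Z^2$ be the primitive vector on the image of the ray of $\gamma_j$.

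The image of $\Phi_j$ can be written as $\Psi_{Q_j,e}(X^{\bar\gamma_j})$. By \eqref{eq:ad}, the coefficients of $Q_j$ are those of $\Ad(\Phi_j)X^{m_j}$, where $m_j\in L_0$ has image $\bar m_j$ with $\det(\bar\gamma_j,\bar m_j)=1$. Apply Theorem \ref{thm:two} with $v^e$ in place of $v$, and then \eqref{eq:Pi} and Lemma \ref{lem:cone}(2). We find that the coefficient of $X^{m+\gamma}$ in $\Ad(\Phi_i')X^m$ is a polynomial over $\cC_\Z$ in the coefficients of the $Q_j$.

This polynomial is homogeneous of weight $\gamma$. So each coefficient occurring in it either has smaller degree, or is the coefficient of weight $\gamma$ for $\Phi_i$. All of these are already known to be positive.
\end{proof}

\begin{theorem}\label{thm:theta}
For every $m\in L$ and every generic $\theta$, all coefficients of $\vartheta_m^\theta$ are positive. The structure constants of the theta functions lie in $\sum_jv^j\cC_\Z[\bh]$.
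\end{theorem}

\begin{proof}
The last factor in \eqref{eq:broken} is positive by Theorem \ref{thm:walls} and the remark after \eqref{eq:ad}. The first statement follows by induction on the degree of $m'-m$. The structure constant $\pr_m(\vartheta_{m_1}\vartheta_{m_2})$ is the coefficient of $X^m$ in $\vartheta_{m_1}^\theta\vartheta_{m_2}^\theta$, for $\theta$ near $\theta_m$. This gives the second statement.
\end{proof}

\subsection{Cluster monomials}

\begin{lemma}[cf.\ {\cite[Proposition 7.1]{GHKK}}]\label{lem:transport}
Let $\bs'=\mu_k(\bs)$, and let $Y'$ be a theta function of $\bs'$ that is a Laurent polynomial. Then $Y=\mu_k^*(Y')$ is a Laurent polynomial and a theta function of $\bs$.
\end{lemma}

\begin{proof}
We use the notation of Section \ref{sec:mut}. By \eqref{eq:shear}, $\tau(Y)=\Ad\Psi'(Y')$. Choose a generic $\theta$ that is positive on $\tau(K_-)$ and slightly negative on $w_k'$. By Proposition \ref{prop:mut}, $(g_{\bs'})_-^\theta=\Psi'$. So the series $\Ad\Psi'(Y')=(Y')^\theta$ has positive coefficients.

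On each coset of $\Z w$, the map $\Ad\Psi'$ multiplies or divides by a polynomial \eqref{eq:Pi}, which has positive coefficients and constant term $1$. In the case of division, the quotient is positive and its product with that polynomial is finite. Since nothing can cancel, the quotient is finite. Thus $Y$ is a Laurent polynomial.

Proposition \ref{prop:mut} now gives
\begin{align*}
Y^\theta&=\Ad(B_-^\theta\Psi)Y=(Y')^\theta&&\text{if }\theta(w)<0,\\
\tau(Y^\theta)&=\Ad\bigl(\tau(A_-^\theta)\Psi'\bigr)Y'=(Y')^{\theta\circ\tau^{-1}}&&\text{if }\theta(w)>0.
\end{align*}
Hence $\pr_m(Y)=\pr'_m(Y')$ if $\omega(w,m)\le0$, and $\pr_m(Y)=\pr'_{\tau m}(Y')$ if $\omega(w,m)\ge0$. So exactly one $\pr_m(Y)$ equals $1$, and the others vanish.
\end{proof}

\begin{theorem}\label{thm:main}
In every seed, every cluster monomial is a theta function and a Laurent polynomial with coefficients in $\cC_\Z[\bh]$.
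\end{theorem}

\begin{proof}
In its own seed, a cluster monomial is a theta function by Lemma \ref{lem:initial}. Apply Lemma \ref{lem:transport} along a sequence of mutations, and then Theorem \ref{thm:theta}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:intro}]
For real $v>0$ we have $z^2\ge0$ and $[2]>0$. So every nonzero element of $\cC$ takes a positive value there. This proves (1), and (2) is the case $v=1$. By P\'olya's theorem \cite{Pol}, a Laurent polynomial in $q$ that is positive on $(0,\infty)$ has nonnegative coefficients after multiplication by a large power of $1+q$. Applying this to $A(z^2)$ and $B(z^2)$ gives (3).
\end{proof}

The same argument shows that a theta function, or a product of two of them expanded in the theta basis, has the same support as its specialization at $v=1$. In particular, it is a finite sum exactly when its specialization is.

\subsection{More on positivity}\label{sec:more}
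The semiring in Theorem \ref{thm:intro2} cannot be replaced by $\N[v^{\pm1}]$.

\begin{example}
Take $\gamma_1=(1,0)$ and $\gamma_2=(0,1)$ in Section \ref{sec:two}. The coefficient of $h_{1,2}h_{2,3}u$ in $f_{(2,3)}$ comes from a single commutator. It equals
\[
\frac{\{1\}\{6\}}{\{2\}\{3\}}=q-1+q^{-1}=1+z^2,
\]
which is the weight $\chi$ of the non-simple curve $x^2y^3$. Negative coefficients of this kind were found for quantum greedy elements in \cite{LLRZ} and for quantum theta functions in \cite{CFM}.
\end{example}

Nor can $z^2=q+q^{-1}-2$ be replaced by $q+q^{-1}-c$ with $c<2$, even for cluster monomials. If $d_k=1$, then $[l]$ occurs as a coefficient in $\mu_k^*(X^{le_k'})$. For odd $l\geq3$ it vanishes at $q+q^{-1}=2\cos(2\pi/l)$, and these values tend to $2$.

What we leave open is whether the factor $(1+q)^l$ in Corollary \ref{cor:intro}(3) can be omitted. Because of the counterexample in \cite{CFM}, a proof would have to use a property of cluster monomials that general theta functions do not have.

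\end{document}
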